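# Positivity and minimality of the CM degree: filtrations, adjoint test configurations and spectral distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the CM degree of a polarized family over a curve is nonnegative as soon as one fibre is a K-semistable normal pair. We also prove that such a fibre minimizes the CM degree among all fillings of the punctured family. The polarization is arbitrary. Both results come from approximating a filtration on the section ring of the fibre, in the spectral distance, by test configurations whose Mabuchi invariants are controlled by the family.

It follows that the CM line bundle is ample on every complete family of uniformly K-stable klt varieties in which each member occurs finitely many times.

**Table of contents**

1. Introduction
2. Filtrations, test configurations and families
3. Adjoint filtrations, log canonical models and the Mabuchi invariant
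4. Maximum principles, weak positivity and nef thresholds

## 1. Introduction

The aim of this article is to show that the K-stability of a single fibre controls the CM degree of a whole polarized family. The question comes from moduli theory, where K-stable varieties are expected to form separated moduli spaces polarized by the CM line bundle of Paul–Tian [PT]. Two conjectures express the numerical side of this expectation: *CM positivity* and Odaka's *CM minimization*. See [CP, Ha1, Ha2] for their history.

We work over $\mathbb C$. A *family* consists of the following data:

- a surjective morphism $f:\mathcal X\to C$ with connected fibres, from a normal projective variety of dimension $n+1\ge2$ to a smooth projective curve;
- an effective $\mathbb Q$-divisor $\Delta$ such that $\mathcal K:=K_{\mathcal X/C}+\Delta$ is $\mathbb Q$-Cartier;
- an $f$-ample $\mathbb Q$-line bundle $\mathcal L$.

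Let $F$ be the class of a fibre, $V=\mathcal L^n\cdot F$ and $\bar S=-nV^{-1}\,\mathcal K\cdot\mathcal L^{n-1}\cdot F$. The *CM degree* is
$$\mathrm{CM}(f)=\frac1V\Big(\mathcal K\cdot\mathcal L^n+\frac{\bar S}{n+1}\,\mathcal L^{n+1}\Big).$$
It does not change when a multiple of $F$ is added to $\mathcal L$.

Fix $c\in C$ such that the scheme $X=f^{-1}(c)$ is a normal variety not contained in $\operatorname{Supp}\Delta$. Put $B=\Delta|_X$ and $L=\mathcal L|_X$. We call $(X,B,L)$ a *normal fibre*. A *filling at $c$* is a second family $f':(\mathcal X',\Delta',\mathcal L')\to C$, identified with $f$ over $C\setminus\{c\}$.

On the side of stability, a normal ample test configuration $\mathcal T$ of $(X,B,L)$ has a Mabuchi invariant $M(\mathcal T)$ and a norm $J(\mathcal T)$ [BHJ]. Let $\sigma$ be the infimum of $M(\mathcal T)/J(\mathcal T)$ over those $\mathcal T$ with $J(\mathcal T)>0$. The fibre is *K-semistable* if $\sigma\ge0$, and *uniformly K-stable* if $\sigma>0$.

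On the side of families, the section ring of $(X,L)$ carries two kinds of filtrations, recalled in Section 2.3. The Harder–Narasimhan filtrations of the bundles $f_*(k\mathcal L)$ induce a filtration $\mathcal F^{\rm HN}$, and a filling $f'$ induces a filtration $\mathcal F^{f'}$. Filtrations are compared by spectral distances $d_p$, and the norm $J\ge0$ extends to them. Our main result is the following.

**Theorem 1.1.** *Suppose that $f$ has a K-semistable normal fibre $(X,B,L)$ over $c$. Then*
$$\mathrm{CM}(f)\ \ge\ \sigma\, J(\mathcal F^{\rm HN})\ \ge\ 0,\tag{1.1}$$
*and every filling $f'$ at $c$ satisfies*
$$\mathrm{CM}(f')-\mathrm{CM}(f)\ \ge\ \sigma\, J(\mathcal F^{f'})\ \ge\ 0.\tag{1.2}$$

Nothing is assumed about the other fibres of $f$, or about the fibre of $f'$ over $c$. A K-semistable pair is log canonical (lc) by [Od] and [BHJ, Theorem 9.1]. Theorem 1.1 therefore follows from the next statement, which involves no stability hypothesis.

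**Theorem 1.2.** *Let $(X,B,L)$ be an lc normal fibre. Let $(\mathcal F,m)$ be either $(\mathcal F^{\rm HN},\mathrm{CM}(f))$ or $(\mathcal F^{f'},\mathrm{CM}(f')-\mathrm{CM}(f))$. There are normal ample test configurations $\mathcal T_j$ of $(X,L)$ such that, for all $p\in[1,+\infty[$,*
$$d_p(\mathcal F^{\mathcal T_j},\mathcal F)\to0,\qquad J(\mathcal T_j)\to J(\mathcal F),\qquad \limsup_{j\to\infty} M(\mathcal T_j)\le m.$$

We also obtain results over bases of any dimension. Let $T$ be a complete normal variety and $f:\mathcal X\to T$ a flat projective morphism with normal connected fibres. Assume that $\mathcal K=K_{\mathcal X/T}$ is $\mathbb Q$-Cartier, and let $\mathcal L$ be $f$-ample. Replacing intersection numbers by Deligne pairings in the formula for $\mathrm{CM}(f)$ defines a $\mathbb Q$-line bundle $\lambda_{\rm CM}$ on $T$. Its degree on a curve is the CM degree of the pulled-back family. We say that $f$ has *maximal variation* if, over some dense open subset of $T$, each polarized fibre is isomorphic to only finitely many others.

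**Theorem 1.3.**

*a) If the very general fibre is K-semistable, then $\lambda_{\rm CM}$ is pseudoeffective. If all fibres are K-semistable, it is nef.*

*b) If the very general fibre is klt and uniformly K-stable, and $f$ has maximal variation, then $\lambda_{\rm CM}$ is big.*

*c) If all fibres are klt and uniformly K-stable, and each is isomorphic to only finitely many others, then $\lambda_{\rm CM}$ is ample.*

**Remark 1.4.** a) Positivity was known in the following cases:

- smooth families with constant scalar curvature Kähler (cscK) metrics [FS, DN];
- asymptotically Hilbert semistable fibres [FR];
- canonical polarizations [PX];
- Fano fibres [CP, XZ];
- Hattori's specially K-stable varieties [Ha2].

b) Minimization was known for canonical polarizations [WX], and for Calabi–Yau and Fano fibres. Hattori [Ha1], who reviews these cases, proved it for specially K-stable fibres and for smooth cscK fibres.

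c) Trusiani [Tr] recently proved that uniformly K-stable manifolds carry cscK metrics, so the analytic results above apply to them. We do not use this. To my knowledge, Theorem 1.1 was open for general K-semistable pairs, and Theorem 1.3 was open for general klt fibres.

d) We do not treat non-normal fibres over $c$. We also do not prove strict positivity for fibres that are K-stable but not uniformly so.

The strategy resembles that of Finski [Fi], who identified the chordal distance between geodesic rays with the spectral distance between filtrations. There, a geometric quantity is read from the spectrum of a filtration, and general filtrations are approximated by finitely generated ones. The hard inequality comes from a maximum principle that holds only after twisting by the canonical bundle.

In [Fi] this twist is an error term. Here it is the quantity we want to measure, because $\mathcal K\cdot\mathcal L^n$ is, up to a constant factor, the derivative of $\mathcal L^{n+1}$ in the direction $\mathcal K$. We start from the filtration attached to $\mathcal L-\epsilon\mathcal K$, approximate it at a finite level $k$, and twist the approximation back by $\epsilon$ times the canonical class. The resulting *adjoint filtration* comes from a log canonical model, so it is a test configuration. A maximum principle places it below the filtration attached to $\mathcal L$, for every $k$. We may therefore take $k$ large first and $\epsilon$ small afterwards. The Khovanskii–Teissier inequality then turns the comparison of spectra into a bound on $M$.

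Several ingredients have precedents. Harder–Narasimhan filtrations were used for CM positivity in [CP, XZ], and $\mathcal F^{f'}$ appears in [BX, Ha1, Fr]. Perturbing a non-Archimedean metric by a small multiple of the log discrepancy is an idea of Darvas–Zhang [DZ]. The use of log canonical models to improve test configurations goes back to Li–Xu [LX].

Section 2 contains the preliminaries and the applications of Theorem 1.1. Section 3 constructs the test configurations and proves Theorem 1.2, assuming the maximum principle. That principle is established in Section 4.

**Notations.** Tensor products of line bundles are written additively. Degrees of sections are always sufficiently divisible, and limits are taken along such degrees. For a valuation $v$ and a section $s$, the number $v(s)$ is computed in a local trivialization at the centre of $v$. We write $\mu_{\min}$ and $\mu_{\max}$ for the extreme Harder–Narasimhan slopes of a vector bundle on a curve.

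## 2. Filtrations, test configurations and families

This section sets up the objects that appear in Theorem 1.2. Section 2.1 concerns spectra of filtrations, Section 2.2 test configurations, and Section 2.3 the filtrations defined by a family. Applications are given in Section 2.4.

### 2.1. Spectral invariants of filtrations

Put $R_k=H^0(X,kL)$ and $N_k=\dim R_k$. A *filtration* $\mathcal F$ consists of decreasing, left-continuous families of subspaces $\mathcal F^\lambda R_k$, $\lambda\in\mathbb R$, with two properties:

- $\mathcal F^\lambda R_k\cdot\mathcal F^{\lambda'}R_{k'}\subset\mathcal F^{\lambda+\lambda'}R_{k+k'}$;
- the weights $w(s)=\sup\{\lambda:s\in\mathcal F^\lambda R_k\}$ of nonzero sections are $O(k)$.

The filtration is *nonnegative* if all weights are nonnegative.

Let $\lambda_{k,i}$ be the weights of a basis of $R_k$ adapted to $\mathcal F$. By [BC], the measures $N_k^{-1}\sum_i\delta_{\lambda_{k,i}/k}$ converge to a probability measure $\nu$. The maximum of its support is $\lambda_{\max}(\mathcal F)=\sup_{k,i}\lambda_{k,i}/k$. Let $S(\mathcal F)$ be the mean of $\nu$, and put
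$$J(\mathcal F)=\lambda_{\max}(\mathcal F)-S(\mathcal F),\qquad \operatorname{vol}(\mathcal F)=(n+1)L^n\,S(\mathcal F)=\lim_{k\to\infty}\frac{(n+1)!}{k^{n+1}}\sum_i\lambda_{k,i}.$$

Two filtrations have a common adapted basis $(e_i)$ in each degree. Their *spectral distance* is the following limit, which exists by [CM]:
$$d_p(\mathcal F,\mathcal F')=\lim_{k\to\infty}\frac1k\Big(\frac1{N_k}\sum_i|w(e_i)-w'(e_i)|^p\Big)^{1/p}.$$
Convergence in $d_1$ implies weak convergence of the measures $\nu$. Hence $\lambda_{\max}$ is lower semicontinuous for $d_1$.

Write $\mathcal F\preceq\mathcal F'$ if, for every $\eta>0$, we have $w\le w'+\eta k$ on $R_k$ for all sufficiently divisible $k$. In that case
$$\lambda_{\max}(\mathcal F)\le\lambda_{\max}(\mathcal F'),\qquad d_1(\mathcal F,\mathcal F')=S(\mathcal F')-S(\mathcal F).\tag{2.1}$$

We need two approximation results.

**(A1)** Let $(s_i)$ be an adapted basis of $R_k$ and $\lambda_i=\lfloor w(s_i)\rfloor$. Let $\mathcal F^{(k)}$ be the filtration of $\bigoplus_jR_{jk}$ whose piece of index $\lambda$ is spanned by the monomials $\prod s_i^{\beta_i}$ with $\sum\beta_i\lambda_i\ge\lambda$. Then $\operatorname{vol}(\mathcal F^{(k)})\to\operatorname{vol}(\mathcal F)$ as $k\to\infty$ [BJ, Theorem 3.18].

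**(A2)** If $\tau<\lambda_{\max}(\mathcal F)$, the volume of the graded linear series generated by $\mathcal F^{q\tau}R_q$ tends to $L^n\,\nu([\tau,+\infty[)$ as $q\to\infty$ [BC, §1], [LM, Theorem 3.5].

### 2.2. Test configurations and the Mabuchi invariant

We follow [BHJ] and compactify all test configurations. Thus $\mathcal T=(Z,\Pi)$ consists of a $\mathbb G_m$-equivariant projective morphism $\pi:Z\to\mathbb P^1$ from a variety, together with a linearized $\mathbb Q$-line bundle $\Pi$. Away from the fibre $Z_0$ over $t=0$, it is identified with $(X,L)\times(\mathbb P^1\setminus\{0\})$. It is *ample* if $\Pi$ is $\pi$-ample.

The filtration $\mathcal F^{\mathcal T}$ is defined as follows: $s\in R_k$ has weight at least $\lambda\in\mathbb Z$ if $t^{-\lambda}s$ extends across $Z_0$ as a section of $k\Pi$. For ample $\mathcal T$ one has
$$\Pi^{n+1}=\operatorname{vol}(\mathcal F^{\mathcal T}),\qquad J(\mathcal T)=J(\mathcal F^{\mathcal T}).$$
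If moreover $\mathcal F^{\mathcal T}$ is nonnegative, then $\Pi$ is nef. Indeed, for an adapted basis $(e_i)$, the global sections $e_i$ and $t^{-w(e_i)}e_i$ generate $k\Pi$.

For normal $Z$, let $B_Z$ be the closure of $B\times(\mathbb P^1\setminus\{0\})$. Set
$$K^{\log}_Z=K_Z+B_Z+(Z_0)_{\rm red}-\pi^*(K_{\mathbb P^1}+[0]),\qquad M(\mathcal T)=\frac1V\Big(K_Z^{\log}\cdot\Pi^n+\frac{\bar S}{n+1}\Pi^{n+1}\Big).$$
A normal ample $\mathcal T$ with $J(\mathcal T)=0$ is trivial and has $M(\mathcal T)=0$. So $M\ge\sigma J$ holds for all normal ample test configurations of a K-semistable pair. Adding a multiple of $Z_0$ to $\Pi$ changes neither $M$ nor $J$.

### 2.3. The two filtrations defined by a family

Let $\varpi$ be a uniformizer of $\mathcal O_{C,c}$. For an $f$-ample $\mathbb Q$-line bundle $\mathcal N$, let $\mathcal R_k(\mathcal N)$ be the stalk of $f_*(k\mathcal N)$ at $c$. Then $\mathcal R_k(\mathcal N)/\varpi=H^0(X,k\mathcal N|_X)$. A filtration $\widehat{\mathcal F}$ of the modules $\mathcal R_k(\mathcal N)$ by submodules therefore induces a filtration $\mathcal F$ on the fibre, by taking images.

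For small rational $\epsilon\ge0$, put $\mathcal L_\epsilon=\mathcal L-\epsilon\mathcal K$. This is $f$-ample.

*The Harder–Narasimhan case.* For a vector bundle $\mathcal E$ on $C$, let $\mathrm{HN}^\lambda\mathcal E$ be the largest subsheaf with $\mu_{\min}\ge\lambda$. It is a subbundle. We let $\widehat{\mathcal F}^\lambda_\epsilon\mathcal R_k(\mathcal L_\epsilon)$ be the stalk of $\mathrm{HN}^\lambda f_*(k\mathcal L_\epsilon)$. These submodules are compatible with multiplication, because $\mu_{\min}$ is additive under tensor products in characteristic zero. We put $\mathcal F^{\rm HN}=\mathcal F_0$.

Let $W\subset f_*(q\mathcal N)$ be a nonzero subbundle with base ideal $\mathfrak b$. Let $\rho:\mathcal Y\to\mathcal X$ be a resolution with $\mathfrak b\mathcal O_{\mathcal Y}=\mathcal O(-D)$. Then $W$ defines a morphism $\mathcal Y\to\mathbb P(W)$. On $\mathbb P(W)$, the class $\mathcal O(1)-\lambda F$ is ample for $\lambda<\mu_{\min}(W)$. Hence
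$$q\rho^*\mathcal N-D-\lambda F\quad\text{is semiample for rational }\lambda<\mu_{\min}(W).\tag{2.2}$$
In particular, $q\mathcal N-\mu_{\max}(f_*q\mathcal N)F$ is pseudoeffective.

*The case of a filling.* Put $\mathcal L'_\epsilon=\mathcal L'-\epsilon\mathcal K'$. The lattices $\mathcal R_k(\mathcal L_\epsilon)$ and $\mathcal R_k(\mathcal L'_\epsilon)$ lie in the same vector space over $\mathbb C(C)$. We set
$$\widehat{\mathcal F}^\lambda_\epsilon\mathcal R_k(\mathcal L_\epsilon)=\mathcal R_k(\mathcal L_\epsilon)\cap\varpi^{\lceil\lambda\rceil}\mathcal R_k(\mathcal L'_\epsilon),\qquad \mathcal F^{f'}=\mathcal F_0.$$

Let $\mathcal W$ be the normalized graph of $\mathcal X\dashrightarrow\mathcal X'$. On $\mathcal W$, write $\mathcal L'-\mathcal L=D_L$ and $\mathcal K'-\mathcal K=D_K$, where $D_L$ and $D_K$ are $\mathbb Q$-Cartier divisors supported over $c$. For $s\in\mathcal R_k(\mathcal L_\epsilon)$ and $\lambda\in\mathbb Z$,
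$$s\in\widehat{\mathcal F}_\epsilon^\lambda\iff v(s)+k\,v(D_L-\epsilon D_K)\ge\lambda\ \text{ for all } v.\tag{2.3}$$
Here $v$ runs over the valuations of the components of $\mathcal W_c$, normalized by $v(\varpi)=1$. Since $\mathcal X'$ is normal, it suffices to test the components of $\mathcal X'_c$.

Adding a multiple of the fibre to $\mathcal L$ in the first case, or to $\mathcal L'$ in the second, only translates these filtrations. This does not affect Theorem 1.2.

**Lemma 2.1.** *After such a twist, $\mathcal F_\epsilon$ is a nonnegative filtration for all small rational $\epsilon\ge0$. Moreover, there are $a>0$ and $\kappa\in\mathbb R$ such that*
$$\operatorname{vol}(\mathcal F_\epsilon)=a-(n+1)\kappa\epsilon+O(\epsilon^2),\qquad m=\frac1V\Big(\kappa+\frac{\bar S}{n+1}a\Big).$$

*Proof.* In the first case, twist so that $\mathcal L$ is ample. Then $f_*(k\mathcal L_\epsilon)$ is globally generated, so its slopes are nonnegative. They are $O(k)$ by (2.2). Their sum, with multiplicities, is $\deg f_*(k\mathcal L_\epsilon)$, so Riemann–Roch gives $\operatorname{vol}(\mathcal F_\epsilon)=\mathcal L_\epsilon^{n+1}$. Take $a=\mathcal L^{n+1}$ and $\kappa=\mathcal K\cdot\mathcal L^n$.

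In the second case, twist so that $\mathcal W_c\le D_L-\epsilon D_K\le b\,\mathcal W_c$ for some $b$ and all small $\epsilon$. By (2.3), all weights in degree $k$ are at least $k$. Testing (2.3) on $\operatorname{ord}_X$ shows that they are at most $bk$.

The weights are the exponents of the elementary divisors of the two lattices. Their sum is therefore $\deg f'_*(k\mathcal L'_\epsilon)-\deg f_*(k\mathcal L_\epsilon)$, and $\operatorname{vol}(\mathcal F_\epsilon)=\mathcal L_\epsilon'^{\,n+1}-\mathcal L_\epsilon^{n+1}$. Take $a=\mathcal L'^{\,n+1}-\mathcal L^{n+1}$ and $\kappa=\mathcal K'\cdot\mathcal L'^{\,n}-\mathcal K\cdot\mathcal L^n$. ∎

### 2.4. Uniqueness of fillings and ampleness of the CM line bundle

We now derive consequences of Theorem 1.1. The first extends the uniqueness of stable fillings, proved for Fano pairs by Blum–Xu [BX], to uniformly K-stable pairs with any polarization.

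**Corollary 2.2.** *Suppose that $(X,B,L)$ is uniformly K-stable and $\mathrm{CM}(f')=\mathrm{CM}(f)$. Then $\mathcal X\dashrightarrow\mathcal X'$ is an isomorphism of pairs, and $\mathcal L'-\mathcal L$ is a multiple of the fibre. The equality of CM degrees holds in particular if the fibre of $f'$ over $c$ is normal and K-semistable.*

*Proof.* The last assertion follows by applying (1.2) in both directions.

By (1.2), we have $J(\mathcal F^{f'})=0$. Twist $\mathcal L'$ so that $D_L$ has coefficient zero along the strict transform of $X$. Then $D_L$ is exceptional and nef over $\mathcal X$, so $D_L\le0$ by the negativity lemma. Thus $\mathcal R_k(\mathcal L')\subset\mathcal R_k(\mathcal L)$.

As $k\mathcal L'$ is relatively generated, some element of $\mathcal R_k(\mathcal L')$ is nonzero on $X$. Hence $S(\mathcal F^{f'})=\lambda_{\max}(\mathcal F^{f'})\ge0$, and
$$0\le\operatorname{vol}(\mathcal F^{f'})=\sum_{j=0}^nD_L\cdot\mathcal L^j\cdot\mathcal L'^{\,n-j}.$$
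Every term on the right is nonpositive, so all of them vanish. Since $\mathcal L+\mathcal L'$ is ample on $\mathcal W$ over $C$, this forces $D_L=0$.

The two relative section rings therefore coincide, and $\mathcal X\simeq\mathcal X'$. Finally, $\Delta'-\Delta$ is a multiple of $X$, and it vanishes because the CM degrees agree. ∎

For Theorem 1.3 we need a bound on the nef threshold, whose proof is postponed to Section 4.3. For a klt pair $(X,B)$ there is $\alpha>0$ such that
$$\alpha\,v(s)\le k\,A_{(X,B)}(v)\tag{2.4}$$
for all nonzero $s\in R_k$ and all divisorial valuations $v$ [BHJ, §9]. Here $A_{(X,B)}$ is the log discrepancy.

**Lemma 2.3.** *Let $f$ be a family over a curve with a klt normal fibre satisfying (2.4). Let $\epsilon\in\,]0,1/\alpha[$ be rational, with $\mathcal L+\epsilon\mathcal K$ being $f$-ample. Then the class*
$$\mathcal L+\epsilon\mathcal K-\big(S(\mathcal F^{\rm HN})-(\epsilon\alpha)^{-n}J(\mathcal F^{\rm HN})\big)F$$
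*is nef.*

We also use the following form of Fujita–Kawamata semipositivity [CP, §6]. Suppose that a family over a curve has klt general fibre, and that $\mathcal M$ is a line bundle with $\mathcal M-\mathcal K$ nef and $f$-ample. Then $f_*\mathcal M$ is nef. When all fibres are normal, a finite base change upgrades this to the following statement, for $\tau\in\mathbb Q$:
$$\mathcal M-\mathcal K-\tau F\ \text{ nef and $f$-ample}\quad\Longrightarrow\quad\mu_{\min}(f_*\mathcal M)\ge\tau.\tag{2.5}$$

*Proof of Theorem 1.3.* For a) and b), Chow's lemma and resolution of singularities let us assume that $T$ is smooth and projective. By [BDPP], a divisor is pseudoeffective exactly when it is nonnegative on all covering families of curves. So a) follows from (1.1). Part c) follows from a) and from b), applied over each subvariety of $T$, by the Nakai–Moishezon criterion. It remains to prove b).

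*Step 1: the classifying map.* We reproduce the argument of Kollár's ampleness lemma [Ko1].

Fix a small rational $\epsilon_0>0$ such that $\mathcal L+\epsilon_0\mathcal K$ is $f$-ample. Choose a divisible $\ell>1/\epsilon_0$ so that $\mathcal M=\ell(\mathcal L+\epsilon_0\mathcal K)$ is relatively very ample and its positive multiples have no higher direct images. Put $\mathcal E=f_*\mathcal M$, of rank $e$. For large $d$, the bundle $\mathcal Q=f_*(d\mathcal M)$, of rank $r$, is a quotient of $\operatorname{Sym}^d\mathcal E$, and the kernel cuts out the fibres.

Let $\mathbb P$ be the bundle of lines in $\mathcal E^{\oplus e}$. Its general point is a point $z\in T$ together with a projective frame of $\mathcal E_z$. Taking the Hilbert point of the fibre gives a rational map from $\mathbb P$ to a Grassmannian $\mathrm{Gr}$. This map is defined by sections of $\mathcal O(dr)\otimes\det\mathcal Q$.

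Let $G$ be the closure of the image of $\mathbb P$ in $\mathrm{Gr}\times T$. Isomorphisms of fibres preserve the canonical class, and the $\ell$-torsion of the Picard group of a fibre is finite. Maximal variation therefore implies that $G\to\mathrm{Gr}$ is generically finite onto its image. So the Plücker bundle is big on $G$.

Let $H$ be ample on $T$. Some $b$-th power of the Plücker bundle, twisted by $H^{-1}$, has a nonzero section on $G$. Pulling this section back to $\mathbb P$ gives a nonzero map
$$\operatorname{Sym}^{drb}(\mathcal E^{\oplus e})\longrightarrow(\det\mathcal Q)^{b}\otimes H^{-1}.\tag{2.6}$$

*Step 2: curves of small CM degree.* The family is defined over a countable algebraically closed subfield of $\mathbb C$. Its very general fibres are conjugate under automorphisms of $\mathbb C$ over that subfield. They therefore share the same $\sigma>0$ and the same $\alpha$.

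Suppose that $\lambda_{\rm CM}$ is not big. By [BDPP] and a), there are smooth curves $C_j\to T$ through very general points whose induced families $f_j$ satisfy
$$\mathrm{CM}(f_j)=o(d_j),\qquad d_j=H\cdot C_j.$$
Any fixed $\mathbb Q$-line bundle on $T$ has degree $O(d_j)$ on $C_j$.

On the total space of $f_j$, put $h_j=\mathcal L^{n+1}/((n+1)V)$ and $\bar{\mathcal L}=\mathcal L-h_jF$. Then
$$\bar{\mathcal L}^{n+1}=0,\qquad \mathcal K\cdot\bar{\mathcal L}^n=o(d_j),\qquad \mathcal K^i\cdot\bar{\mathcal L}^{n+1-i}=O(d_j)\quad\text{for all } i.$$
We have $S(\mathcal F^{\rm HN})=h_j$, and (1.1) gives $J(\mathcal F^{\rm HN})=o(d_j)$. By Lemma 2.3, for each fixed rational $\epsilon\in\,]0,\epsilon_0]$,
$$\bar{\mathcal L}+\epsilon\mathcal K+o(d_j)F\quad\text{is nef.}\tag{2.7}$$

*Step 3: comparison of slopes.* Apply (2.7) with $\epsilon=\epsilon_0-1/\ell$. Together with (2.5), it gives
$$\mu_{\min}(\mathcal E|_{C_j})\ge\ell h_j-o(d_j).$$

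Next, write $\mu_{\max}(\mathcal Q|_{C_j})=d\ell(h_j+u_j)$. By (2.2), the class $\bar{\mathcal L}+\epsilon_0\mathcal K-u_jF$ is pseudoeffective. Intersecting it with the $n$-th power of the class (2.7) yields
$$u_j\cdot\big((\mathcal L+\epsilon\mathcal K)^n\cdot F\big)\le(\bar{\mathcal L}+\epsilon_0\mathcal K)\cdot(\bar{\mathcal L}+\epsilon\mathcal K)^n+o(d_j)\le C_0\,\epsilon\, d_j+o(d_j),$$
where $C_0$ does not depend on $\epsilon$ or $j$. Since $\epsilon$ is arbitrary, $u_j\le o(d_j)$.

The map (2.6) is nonzero on $C_j$. Comparing slopes on its two sides gives
$$drb\,\big(\ell h_j-o(d_j)\big)\le rb\,d\ell\,\big(h_j+o(d_j)\big)-d_j.$$
This is impossible for large $j$. ∎

## 3. Adjoint filtrations, log canonical models and the Mabuchi invariant

Here we prove Theorem 1.2. In Section 3.1 we define adjoint filtrations, state their two main properties and deduce the theorem. The first property is proved in Section 3.2, and the second in Section 4.

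### 3.1. Adjoint filtrations and the proof of Theorem 1.2

Assume that $(X,B)$ is lc. By inversion of adjunction [Ka], the pair $(\mathcal X,\Delta+X)$ is lc near $X$. Let $\mathrm{Val}$ be the set of valuations $r\operatorname{ord}_E$, where $r\in\mathbb Q_{\ge0}$ and $E$ is a prime divisor over $\mathcal X$ whose centre meets $X$. Let $A\ge0$ be the log discrepancy of $(\mathcal X,\Delta+X)$, viewed as a homogeneous function on $\mathrm{Val}$.

We use the filtrations of Lemma 2.1. Fix a small rational $\epsilon>0$ and a divisible $k$. Choose an adapted basis for $\mathcal F_\epsilon$ in degree $k$, and let $\lambda_i\ge0$ be the integer parts of its weights. Lift this basis to elements $s_i\in\widehat{\mathcal F}^{\lambda_i}_\epsilon\mathcal R_k(\mathcal L_\epsilon)$. The $s_i$ have no common zero near $X$, so
$$\varphi(v):=\frac1k\max_i\big(\lambda_i-v(s_i)\big)\ge0\qquad\text{for all }v\in\mathrm{Val}.$$

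The *adjoint filtration* is defined on the section ring of $\mathcal L$ by
$$\widehat{\mathcal G}^\lambda\mathcal R_\ell(\mathcal L)=\big\{s\ :\ v(s)+\ell\varphi(v)+\epsilon\ell A(v)\ge\lceil\lambda\rceil\ \text{ for all }v\in\mathrm{Val}\big\}.\tag{3.1}$$
Its image $\mathcal G$ on the fibre is nonnegative.

Let $P$ be the polarization of the ample test configuration of $(X,\mathcal L_\epsilon|_X)$ defined by $\mathcal F_\epsilon^{(k)}$. It is nef, and $P^{n+1}=\operatorname{vol}(\mathcal F^{(k)}_\epsilon)$. Intersection numbers involving two test configurations are computed on a common resolution.

**Theorem 3.1.** *There is a normal ample test configuration $\mathcal T=(Z,\Pi)$ of $(X,L)$ such that the weights of $\mathcal F^{\mathcal T}$ exceed those of $\mathcal G$ by a nonnegative amount bounded independently of the degree, and*
$$\epsilon\,K_Z^{\log}\cdot\Pi^n=\Pi^{n+1}-P\cdot\Pi^n.\tag{3.2}$$

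**Theorem 3.2 (maximum principle).** *We have $\mathcal G\preceq\mathcal F_0$.*

*Proof of Theorem 1.2.* For each small $\epsilon$, use (A1) and Lemma 2.1 to choose $k$ such that
$$y:=P^{n+1}=a-(n+1)\kappa\epsilon+O(\epsilon^2).\tag{3.3}$$
Let $\mathcal T_\epsilon=(Z,\Pi)$ be given by Theorem 3.1, and put $x=\Pi^{n+1}=\operatorname{vol}(\mathcal G)$. Theorem 3.2 gives $x\le a$.

For a lower bound on $x$, fix an integer $b>0$ with $b\mathcal L+\mathcal K$ being $f$-ample, and put $\theta=b\epsilon$. The class
$$\mathcal H=\mathcal L-(1-\theta)\mathcal L_\epsilon=\epsilon\big(b\mathcal L+(1-\theta)\mathcal K\big)$$
is $f$-ample. Choose $h\in\mathcal R_\ell(\mathcal H)$ that is nonzero on $X$. If $\sum\beta_i=(1-\theta)\ell/k$, then, since $\varphi\ge0$,
$$v\Big(h\prod s_i^{\beta_i}\Big)+\ell\varphi(v)\ge\sum_i\beta_i\big(v(s_i)+k\varphi(v)\big)\ge\sum_i\beta_i\lambda_i.$$
So multiplication by $h$ embeds the piece of index $\lambda$ of $\mathcal F_\epsilon^{(k)}$ in degree $(1-\theta)\ell$ into $\mathcal G^\lambda R_\ell$. Summing dimensions over integers $\lambda\ge1$, we obtain
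$$(1-\theta)^{n+1}y\le x\le a.\tag{3.4}$$

Thus $x\to a$ as $\epsilon\to0$. By (2.1) and Theorem 3.2, we get $d_1(\mathcal F^{\mathcal T_\epsilon},\mathcal F_0)\to0$. The normalized weights are uniformly bounded, so the same holds for each $d_p$ with $p<\infty$. By (2.1) and lower semicontinuity, $\lambda_{\max}$ converges as well. Hence $J(\mathcal T_\epsilon)\to J(\mathcal F_0)$.

Both $P$ and $\Pi$ are nef. The Khovanskii–Teissier inequality gives $P\cdot\Pi^n\ge y^{1/(n+1)}x^{n/(n+1)}$. By (3.2),
$$\epsilon\,K_Z^{\log}\cdot\Pi^n\le g(x),\qquad\text{where } g(u):=u-y^{\frac1{n+1}}u^{\frac n{n+1}}.$$
The function $g$ is increasing for $u\ge(\frac n{n+1})^{n+1}y$. Once $\theta\le\frac1{n+1}$, we deduce from (3.4) and (3.3) that
$$g(x)\le g(a)=a\Big(1-(y/a)^{\frac1{n+1}}\Big)=\kappa\epsilon+O(\epsilon^2).$$
Therefore $K_Z^{\log}\cdot\Pi^n\le\kappa+O(\epsilon)$ and $\Pi^{n+1}=a+O(\epsilon)$. By Lemma 2.1, this gives $M(\mathcal T_\epsilon)\le m+O(\epsilon)$. ∎

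### 3.2. Log canonical models of adjoint filtrations

We prove Theorem 3.1 by taking a log canonical model over a two-dimensional base and then restricting to the fibre. Two results of the minimal model program are needed.

**(M1)** [HX, Theorem 1.1]. Let $(\mathcal Y,\Theta)$ be a dlt pair with rational coefficients, projective over a normal variety $U$, and let $U^0\subset U$ be open. Suppose that the pair has a good minimal model over $U^0$, and that every stratum of $\lfloor\Theta\rfloor$ meets the preimage of $U^0$. Then the pair has a good minimal model over $U$.

**(M2)** [Bi, Theorem 1.8]. Let $(\mathcal Y,\Theta)$ be a $\mathbb Q$-factorial dlt pair, projective and birational over a normal variety. Suppose that $K_{\mathcal Y}+\Theta$ is relatively $\mathbb Q$-linearly equivalent to an effective exceptional divisor. Then a relative minimal model program with scaling terminates and contracts that divisor.

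*Proof of Theorem 3.1.* Throughout the proof, we replace $C$ by a small affine neighbourhood of $c$. We may assume that $(\mathcal X,\Delta+X)$ is lc, that the $s_i$ generate $k\mathcal L_\epsilon$, and that $K_C$ and $\mathcal O(c)$ are trivial. Put $U=C\times\mathbb P^1$.

*Step 1: a log resolution.* Let $\mathfrak a$ be the fractional ideal on $\mathcal X\times\mathbb P^1$ that is generated by the $t^{-\lambda_i}s_i$ near $t=0$ and is trivial elsewhere. The pair formed by $\mathcal X\times\mathbb P^1$ and
$$\Xi=(\Delta+X)\times\mathbb P^1+\mathcal X\times\{0\}$$
is lc. Let $\rho:\mathcal Y\to\mathcal X\times\mathbb P^1$ be a $\mathbb G_m$-equivariant log resolution of $\Xi$ and $\mathfrak a$.

Write $\mathfrak a\mathcal O_{\mathcal Y}=\mathcal O(D)$, so that $D\ge0$, and put $\mathcal P=\rho^*\mathcal L_\epsilon+D/k$. The sections $s_i$ and $t^{-\lambda_i}s_i$ generate $k\mathcal P$. On the strict transform $Y$ of $X\times\mathbb P^1$, the class $\mathcal P$ restricts to the pull-back of $P$.

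Let $\Theta$ be the strict transform of $\Xi$ plus the reduced exceptional divisor. Then
$$K_{\mathcal Y}+\Theta=\rho^*(K_{\mathcal X\times\mathbb P^1}+\Xi)+\mathcal A,$$
where $\mathcal A\ge0$ is exceptional and its coefficients are log discrepancies. Put
$$\mathcal M=\rho^*\mathcal L+D/k+\epsilon\mathcal A.$$
Let $\Gamma\sim_{\mathbb Q}\epsilon^{-1}\mathcal P$ be a general effective divisor with small coefficients. Then $(\mathcal Y,\Theta+\Gamma)$ is log smooth and dlt. Omitting pull-backs from $\mathbb P^1$ in the notation, we have
$$K_{\mathcal Y}+\Theta+\Gamma\sim_{\mathbb Q}\epsilon^{-1}\mathcal M+(K_{\mathbb P^1}+[0]).\tag{3.5}$$

*Step 2: the log canonical model.* Let $U^0=(C\setminus\{c\})\times(\mathbb P^1\setminus\{0\})$. Every prime divisor of $\mathcal Y$ lying over $U\setminus U^0$ has coefficient one in $\Theta$. Subtract from $\Theta$ a small positive multiple of the pull-back of the divisor $U\setminus U^0$. This does not change the $\mathbb Q$-linear equivalence class over $U$. Since the boundary has simple normal crossings, all strata of the remaining reduced part meet the preimage of $U^0$.

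Over $t\ne0$ we have $\mathcal M=\rho^*\mathcal L+\epsilon\mathcal A$, with $\mathcal L$ ample over $U$. Applying (M2) to $\rho$ therefore gives a good minimal model over $U^0$. By (M1), there is one over $U$.

Hence the relative section algebra of $\mathcal M$ over $U$ is finitely generated. Let $\mathcal Z$ be its relative Proj. It is the log canonical model of $(\mathcal Y,\Theta+\Gamma)$ over $U$. It carries a $\mathbb G_m$-action and does not depend on $\Gamma$. The map $\mathcal Y\dashrightarrow\mathcal Z$ is a birational contraction, the push-forward $(\mathcal Z,\Theta_{\mathcal Z}+\Gamma_{\mathcal Z})$ is lc, and $\mathcal M_{\mathcal Z}$ is ample over $U$. Over $t\ne0$, the polarized variety $(\mathcal Z,\mathcal M_{\mathcal Z})$ equals $(\mathcal X,\mathcal L)\times(\mathbb P^1\setminus\{0\})$.

Let $Z'\subset\mathcal Z$ be the closure of $X\times(\mathbb P^1\setminus\{0\})$, and let $Z\to Z'$ be its normalization. Let $\Pi$ be the pull-back of $\mathcal M_{\mathcal Z}$. Then $\mathcal T=(Z,\Pi)$ is a normal ample test configuration of $(X,L)$.

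*Step 3: the filtration.* A valuation $v\in\mathrm{Val}$ has a Gauss extension $\tilde v$ to $\mathcal X\times\mathbb P^1$, given by $\tilde v(\sum a_jt^j)=\min_j(v(a_j)+j)$. Its log discrepancy with respect to $\Xi$ is $A(v)$. Up to a factor, every $\mathbb G_m$-invariant prime divisor over $t=0$ whose centre meets $X\times\{0\}$ arises in this way [BHJ, §4].

We have $\tilde v(D)=k\varphi(v)$. Since $(\mathcal Y,\Theta)$ is lc, we also have $\tilde v(\mathcal A)\le A(v)$, with equality for the components of $\{t=0\}$ on $\mathcal Y$. Thus, for $\lambda\in\mathbb Z$, condition (3.1) says exactly that $t^{-\lambda}s$ is a section of $\ell\mathcal M$ over a neighbourhood of $\{c\}\times\mathbb A^1$.

Sections of $\ell\mathcal M$ and of $\ell\mathcal M_{\mathcal Z}$ coincide. By Serre vanishing over the affine base $C\times\mathbb A^1$, they surject equivariantly onto the sections over $Z'$. So $\mathcal G$ is the filtration of the test configuration $(Z',\mathcal M_{\mathcal Z}|_{Z'})$.

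The normalization is an isomorphism away from $t=0$. Hence a fixed power of $t$ multiplies $\mathcal O_Z$ into $\mathcal O_{Z'}$ near $t=0$. This proves the assertion about weights.

*Step 4: adjunction.* The divisor $Z'$ has coefficient one in $\Theta_{\mathcal Z}$. Adjunction gives
$$(K_{\mathcal Z}+\Theta_{\mathcal Z}+\Gamma_{\mathcal Z})|_Z=K_Z+\mathrm{Diff},$$
where the coefficients of the different are at most one. Over $t\ne0$, the divisor $\Gamma_{\mathcal Z}$ is $\mathbb Q$-Cartier. So the horizontal part of $\mathrm{Diff}$ is $B_Z+\Gamma^h$, where $\Gamma^h$ is the closure of the restriction of $\Gamma_{\mathcal Z}$ to $X\times(\mathbb P^1\setminus\{0\})$.

Let $E$ be a component of $Z_0$. Its image in $\mathcal Z$ has codimension two and lies in the Cartier divisor $\{t=0\}$. It is therefore contained in a component $E'\ne Z'$ of that divisor, and $E'$ has coefficient one in $\Theta_{\mathcal Z}$.

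Localizing at the generic point of the image of $E$, we obtain an lc surface germ with two reduced boundary curves, $Z'$ and $E'$. Such a germ is a cyclic quotient singularity of some index $i\ge1$ [Ko2, §3.3]. The singularity contributes $1-1/i$ to the different, and $E'$ contributes at least $1/i$. So $E$ has coefficient exactly one, and
$$\mathrm{Diff}=B_Z+(Z_0)_{\rm red}+\Gamma^h.$$
Pushing (3.5) forward to $\mathcal Z$ and restricting to $Z$, we get
$$K_Z^{\log}+\Gamma^h\sim_{\mathbb Q}\epsilon^{-1}\Pi.\tag{3.6}$$

Finally, let $\widetilde Z$ be a common resolution of $Y$ and $Z$. Since $\mathcal Z$ does not depend on $\Gamma$, we may choose $\Gamma$ after $\widetilde Z$, so that its pull-back to $\widetilde Z$ contains no component of the fibre over $t=0$. This pull-back then pushes forward to $\Gamma^h$ on $Z$. The projection formula gives $\Gamma^h\cdot\Pi^n=\epsilon^{-1}P\cdot\Pi^n$. Intersecting (3.6) with $\Pi^n$ proves (3.2). ∎

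## 4. Maximum principles, weak positivity and nef thresholds

It remains to prove Theorem 3.2 and Lemma 2.3. For fillings, the maximum principle is a comparison of log discrepancies (Section 4.1). For Harder–Narasimhan filtrations it follows from the positivity of direct images (Section 4.2), which plays the role of Berndtsson's maximum principle in [Fi]. The same positivity gives the nef threshold (Section 4.3).

### 4.1. The maximum principle for fillings

*Proof of Theorem 3.2 for $\mathcal F^{f'}$.* Let $E$ be a component of $\mathcal X'_c$, of multiplicity $b_E$, and let $v=b_E^{-1}\operatorname{ord}_E$. Applying (2.3) to the sections $s_i$ gives
$$\varphi(v)\le v(D_L)-\epsilon\,v(D_K).$$
Comparing log discrepancies on the two models, we find
$$A(\operatorname{ord}_E)-\operatorname{ord}_E(D_K)=A_{(\mathcal X',\Delta'+\mathcal X'_c)}(E)=1-b_E-\operatorname{coeff}_E\Delta'\le0.$$
So $A(v)\le v(D_K)$, and hence $\varphi(v)+\epsilon A(v)\le v(D_L)$.

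By (3.1), any $s\in\widehat{\mathcal G}^\lambda\mathcal R_\ell(\mathcal L)$ therefore satisfies $v(s)+\ell\,v(D_L)\ge\lceil\lambda\rceil$ for all such $v$. By (2.3), this means that $s\in\widehat{\mathcal F}_0^\lambda$. ∎

### 4.2. The maximum principle for Harder–Narasimhan filtrations

We use the following case of the twisted weak positivity theorem of Campana and Fujino [Fu, Theorem 1.1].

**(WP)** Let $(\mathcal Y,\Theta)$ be a projective lc pair, and let $g:\mathcal Y\to C$ be a surjection onto a smooth projective curve. If $j>0$ and $j(K_{\mathcal Y}+\Theta)$ is Cartier, then $g_*\mathcal O(j(K_{\mathcal Y/C}+\Theta))$ is nef.

Call $v\in\mathrm{Val}$ *horizontal* if its centre dominates $C$. For such $v$, the number $A(v)$ is the log discrepancy of $(\mathcal X,\Delta)$.

**Lemma 4.1.** *Let $\mathcal N$ and $\mathcal N+\epsilon\mathcal K$ be $f$-ample, with $\epsilon>0$ rational. Let $W\subset f_*(q\mathcal N)$ be a nonzero subbundle with base ideal $\mathfrak b$, and let $\tau\in\mathbb Q$ satisfy $q\tau<\mu_{\min}(W)$. For all sufficiently divisible $\ell$, every $s\in\mathcal R_\ell(\mathcal N+\epsilon\mathcal K)$ such that*
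$$v(s)+\epsilon\ell A(v)\ge\frac\ell q\,v(\mathfrak b)\quad\text{for all horizontal }v\tag{4.1}$$
*belongs to $\mathrm{HN}^{\ell\tau}f_*\big(\ell(\mathcal N+\epsilon\mathcal K)\big)$.*

*Proof.* Let $\rho:\mathcal Y\to\mathcal X$ be a log resolution of $\Delta$ and $\mathfrak b$, with $\mathfrak b\mathcal O_{\mathcal Y}=\mathcal O(-D)$. Put $g=f\circ\rho$. Define coefficients $c_E$ by
$$K_{\mathcal Y/C}+\sum c_EE=\rho^*\mathcal K+\frac{D}{\epsilon q}.$$
Let $\theta_E=\min(1,\max(0,c_E))$ and $\Theta=\sum\theta_EE$.

By (2.2), we can choose a general effective divisor
$$\Gamma\sim_{\mathbb Q}\epsilon^{-1}\big(\rho^*\mathcal N-D/q-\tau F\big)$$
such that $(\mathcal Y,\Theta+\Gamma)$ is lc. Here $F$ denotes a fixed fibre. Then
$$\epsilon\,(K_{\mathcal Y/C}+\Theta+\Gamma)\sim_{\mathbb Q}\rho^*(\mathcal N+\epsilon\mathcal K)-\tau F+\epsilon\sum(\theta_E-c_E)E.$$
By (WP), for sufficiently divisible $\ell$, the bundle
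$$\mathcal E'=g_*\mathcal O\Big(\ell\rho^*(\mathcal N+\epsilon\mathcal K)+\epsilon\ell\sum(\theta_E-c_E)E\Big)$$
is either zero or has $\mu_{\min}\ge\ell\tau$.

We have $\theta_E>c_E$ only when $c_E<0$, and then $E$ is exceptional. So $\mathcal E'$ is a subsheaf of $f_*(\ell(\mathcal N+\epsilon\mathcal K))$, and hence of its piece $\mathrm{HN}^{\ell\tau}$.

A section $s$ lies in the generic fibre of $\mathcal E'$ exactly when
$$\operatorname{ord}_E(s)\ge\epsilon\ell(c_E-1)=\frac\ell q\operatorname{ord}_E(\mathfrak b)-\epsilon\ell A(\operatorname{ord}_E)$$
for all horizontal $E$ with $c_E>1$. This holds by (4.1). Since $\mathrm{HN}^{\ell\tau}$ is saturated, it contains $s$. ∎

*Proof of Theorem 3.2 for $\mathcal F^{\rm HN}$.* Fix a rational $\tau\in[0,\max_i\lambda_i/k]$. Let $\Sigma$ be the nonempty rational polytope of vectors $\beta=(\beta_i)$ with
$$\beta_i\ge0,\qquad\sum\beta_i=1,\qquad\sum\beta_i\lambda_i\ge k\tau.$$
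Let $j$ be a common denominator of its vertices, and put $q=jk$. For each vertex $\beta$, the monomial $\prod s_i^{j\beta_i}$ lies in $W=\mathrm{HN}^{q\tau}f_*(q\mathcal L_\epsilon)$. So the base ideal $\mathfrak b$ of $W$ satisfies
$$v(\mathfrak b)\le j\min_{\beta\in\Sigma}\sum_i\beta_i\,v(s_i)\qquad\text{for horizontal }v.\tag{4.2}$$

Let $s\in\widehat{\mathcal G}^{\ell\tau}\mathcal R_\ell(\mathcal L)$ be nonzero. Fix a horizontal $v$ and put $u=k\,(v(s)/\ell+\epsilon A(v))$. Applying (3.1) to the valuations $rv$, for rational $r>0$, gives
$$\max_i\big\{(\lambda_i-k\tau)+r\,(u-v(s_i))\big\}\ge0.\tag{4.3}$$

We claim that the convex hull of the points $(\lambda_i-k\tau,\ u-v(s_i))\in\mathbb R^2$ meets the closed positive quadrant. Otherwise, some linear form with nonnegative coefficients would be strictly negative on this hull. Perturbing the coefficients to positive rationals would contradict (4.3).

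So there is $\beta\in\Sigma$ with $\sum\beta_iv(s_i)\le u$. By (4.2), we get $v(\mathfrak b)\le ju$, which is (4.1).

Let $\eta>0$ be rational. Lemma 4.1, applied with $\mathcal N=\mathcal L_\epsilon$ and slope $\tau-\eta$, now gives
$$\widehat{\mathcal G}^{\ell\tau}\mathcal R_\ell(\mathcal L)\subset\widehat{\mathcal F}_0^{\ell(\tau-\eta)}\mathcal R_\ell(\mathcal L)$$
for all sufficiently divisible $\ell$.

Testing (3.1) on the trivial valuation shows that the weights of $\mathcal G$ in degree $\ell$ lie in $[0,\ell\max_i\lambda_i/k]$. Apply the last inclusion to the finitely many $\tau\in\eta\mathbb N$ in $[0,\max_i\lambda_i/k]$. We obtain $w_{\mathcal G}\le w_{\mathcal F_0}+2\eta\ell$ for all sufficiently divisible $\ell$. ∎

This completes the proofs of Theorems 1.2 and 1.1.

### 4.3. The nef threshold

*Proof of Lemma 2.3.* Write $\mathcal F=\mathcal F^{\rm HN}$ and $\delta=(\epsilon\alpha)^n$. Choose rational numbers
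$$\tau<\tau_1<\lambda_{\max}(\mathcal F)-J(\mathcal F)/\delta.$$
Markov's inequality gives $\nu(]-\infty,\tau_1[)<\delta$. By (A2), there is $q$ such that $\mathcal F^{q\tau_1}R_q$ generates a graded linear series of volume greater than $(1-\delta)V$. Let $\mathfrak b$ be the base ideal of $W=\mathrm{HN}^{q\tau_1}f_*(q\mathcal L)$.

Let $E$ be a prime divisor over $X$, and put $y=\operatorname{ord}_E(\mathfrak b|_X)/q$. Consider the Okounkov body of $L$ for a flag starting with $E$ [LM]. Since $L$ is ample, the first coordinate $x_1$ ranges over an interval $[0,\tau_E]$. By (2.4), we have $\tau_E\le A_{(X,B)}(E)/\alpha$.

By convexity, the part $\{x_1\le y\}$ of the body contains a homothetic copy of the whole body, of ratio $y/\tau_E$. The body of our linear series lies in $\{x_1\ge y\}$. Therefore
$$(1-\delta)V<\big(1-(y/\tau_E)^n\big)V,$$
which gives $y\le\epsilon A_{(X,B)}(E)$.

So the pair $(X,B)$ remains lc after adding the ideal $\mathfrak b|_X$ with exponent $1/(\epsilon q)$. Apply inversion of adjunction [Ka] to an average of general divisors cut out by $W$ near $X$. It shows that $v(\mathfrak b)\le\epsilon q\,A(v)$ for all horizontal $v$.

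Thus every section satisfies (4.1) with $\mathcal N=\mathcal L$. Lemma 4.1 gives $\mu_{\min}\big(f_*\ell(\mathcal L+\epsilon\mathcal K)\big)\ge\ell\tau$. Since $\ell(\mathcal L+\epsilon\mathcal K)$ is relatively generated, the class $\mathcal L+\epsilon\mathcal K-\tau F$ is nef.

Let $\tau$ tend to $\lambda_{\max}(\mathcal F)-J(\mathcal F)/\delta$. The lemma follows, because $S(\mathcal F)\le\lambda_{\max}(\mathcal F)$ and $F$ is nef. ∎

## References

[BC] S. Boucksom, H. Chen, *Okounkov bodies of filtered linear series*, Compos. Math. 147 (2011).

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

[BHJ] S. Boucksom, T. Hisamoto, M. Jonsson, *Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs*, Ann. Inst. Fourier 67 (2017).

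[Bi] C. Birkar, *Existence of log canonical flips and a special LMMP*, Publ. Math. IHÉS 115 (2012).

[BJ] S. Boucksom, M. Jonsson, *A non-Archimedean approach to K-stability, I: Metric geometry of spaces of test configurations and valuations*, Ann. Inst. Fourier.

[BX] H. Blum, C. Xu, *Uniqueness of K-polystable degenerations of Fano varieties*, Ann. of Math. 190 (2019).

[CM] H. Chen, C. Maclean, *Distribution of logarithmic spectra of the equilibrium energy*, Manuscripta Math. 146 (2015).

[CP] G. Codogni, Z. Patakfalvi, *Positivity of the CM line bundle for families of K-stable klt Fano varieties*, Invent. Math. 223 (2021).

[DN] R. Dervan, P. Naumann, *Moduli of polarised manifolds via canonical Kähler metrics*, arXiv preprint (2018).

[DZ] T. Darvas, K. Zhang, *A YTD correspondence for constant scalar curvature metrics*, arXiv preprint (2025).

[Fi] S. Finski, *Geometry at the infinity of the space of positive metrics: test configurations, geodesic rays and chordal distances*, arXiv preprint (2023).

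[Fr] G. Frey, *A lower bound on the Calabi functional for a degeneration of polarized varieties*, arXiv:2604.14040.

[FR] J. Fine, J. Ross, *A note on positivity of the CM line bundle*, Int. Math. Res. Not. (2006).

[FS] A. Fujiki, G. Schumacher, *The moduli space of extremal compact Kähler manifolds and generalized Weil–Petersson metrics*, Publ. RIMS 26 (1990).

[Fu] O. Fujino, *Notes on the weak positivity theorems*, Adv. Stud. Pure Math. 75 (2017).

[Ha1] M. Hattori, *Minimizing CM degree and specially K-stable varieties*, Int. Math. Res. Not. (2024).

[Ha2] M. Hattori, *Special K-stability and positivity of CM line bundles*, arXiv preprint.

[HX] C. Hacon, C. Xu, *Existence of log canonical closures*, Invent. Math. 192 (2013).

[Ka] M. Kawakita, *Inversion of adjunction on log canonicity*, Invent. Math. 167 (2007).

[Ko1] J. Kollár, *Projectivity of complete moduli*, J. Differential Geom. 32 (1990).

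[Ko2] J. Kollár, *Singularities of the minimal model program*, Cambridge University Press, 2013.

[LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[LX] C. Li, C. Xu, *Special test configuration and K-stability of Fano varieties*, Ann. of Math. 180 (2014).

[Od] Y. Odaka, *The GIT stability of polarized varieties via discrepancy*, Ann. of Math. 177 (2013).

[PT] S. Paul, G. Tian, *CM stability and the generalized Futaki invariant II*, Astérisque 328 (2009).

[PX] Z. Patakfalvi, C. Xu, *Ampleness of the CM line bundle on the moduli space of canonically polarized varieties*, Algebr. Geom. 4 (2017).

[Tr] A. Trusiani, *A solution to the Yau–Tian–Donaldson conjecture through special Fujita approximations*, arXiv:2605.30063.

[WX] X. Wang, C. Xu, *Nonexistence of asymptotic GIT compactification*, Duke Math. J. 163 (2014).

[XZ] C. Xu, Z. Zhuang, *On positivity of the CM line bundle on K-moduli spaces*, Ann. of Math. 192 (2020).
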